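\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HP}{\mathbb{H}P^\infty}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\holim}{holim}

\title{$\Zh$-absorption is not detected by characteristic classes}
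\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple, unital, infinite dimensional AF algebra we construct a simple, unital AH algebra with the same Elliott invariant which is not $\Zh$-absorbing, although it has no Chern class obstruction to comparison. It satisfies strict comparison and tracial $\Zh$-absorption once a common projection may be added to both sides of each Cuntz inequality. It is built over a compactum which has cohomological dimension at most three and is acyclic for every generalized cohomology theory. Nevertheless, its radius of comparison and stable rank are infinite, and $\Zh$ does not embed into it unitally. The obstruction comes from the Sullivan conjecture.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the ways in which a simple nuclear $C^*$-algebra can fail to absorb the Jiang--Su algebra $\Zh$. Hirshberg and Orovitz \cite{HO} showed that, for simple, separable, unital, nuclear algebras, $\Zh$-absorption is equivalent to tracial $\Zh$-absorption. The latter asks for approximately central order zero maps whose defect is small in the Cuntz semigroup. The recent solution of the Toms--Winter conjecture (\cite{EHSSTW,OAI}) shows that in the infinite dimensional case it is also equivalent to strict comparison. Every failure of $\Zh$-absorption is therefore a failure of comparison, and one would like to know what causes such failures.

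The stably finite examples of Villadsen \cite{V1,V2}, Toms \cite{Toms} and Giol--Kerr \cite{GK} all rest on Chern classes. If a vector bundle $E$ embeds into $Q$, then $c(Q)c(E)^{-1}$ is the total Chern class of the complement, so it vanishes in degrees above twice the difference of the ranks. One arranges for this vanishing to fail at every stage of an inductive system, either on the base spaces or on closed subsets of them. Such an obstruction is stable: it also prevents $E\oplus F$ from embedding into $Q\oplus F$, for every bundle $F$. Below we define \emph{stable comparison} and \emph{stable tracial $\Zh$-absorption} by allowing a common summand in the relevant Cuntz inequalities. An algebra with stable comparison has no obstruction of this kind, whichever cohomology theory the Chern classes are taken in. We show that such an algebra can still be very far from $\Zh$-absorbing.

\begin{Thm}\label{thm:main}
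Let $\B$ be a simple, unital, infinite dimensional AF algebra. There is a simple, separable, unital AH algebra $\A$ with the following properties.
\begin{enumerate}
\item $\A$ and $\B$ have isomorphic Elliott invariants.
\item $\A$ has stable comparison and is stably tracially $\Zh$-absorbing.
\item $\A$ is an inductive limit of finite direct sums of matrix algebras and homogeneous algebras over one compact metrizable space $X$. This space is acyclic for every generalized cohomology theory, and its integral cohomological dimension is at most $3$.
\item $\A$ has infinite radius of comparison and infinite stable rank. Neither $\Zh$ nor any $M_m$ with $m\geq2$ embeds unitally into $\A$.
\end{enumerate}
In particular, $\A$ is neither $\Zh$-absorbing nor tracially $\Zh$-absorbing.
\end{Thm}

For instance, $\A$ can have a unique trace and the ordered $K$-theory of the CAR algebra. Thus the Cuntz inequalities in the Toms--Winter theorem and in Theorems 3.3 and 4.1 of \cite{HO} cannot be replaced by their stable versions, even for monotracial algebras. Likewise, cohomological dimension cannot replace covering dimension in the theorem that slow dimension growth implies $\Zh$-absorption (\cite{Winter}). The first simple, unital, nuclear, infinite dimensional algebra with no unital copy of $\Zh$ was found in \cite{DHTW}, using Euler classes.

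We combine several earlier ideas. Our algebras are Goodearl algebras \cite{Goodearl} in which the identity eigenvalue map is twisted by a vector bundle; twisted connecting maps were used by Villadsen in \cite{V2}. Bundles over classifying spaces of finite $p$-groups behave like representations, by Dwyer--Zabrodsky \cite{DZ}. We use this principle, in the form of the generalized Sullivan conjecture, to recover each stage of the system from the next one. Neisendorfer \cite{Neisendorfer} and McGibbon \cite{McGibbon} showed that one can kill the stable invariants of a space without changing its maps into completed finite complexes. The use of the Sullivan conjecture to build infinite dimensional compacta of small cohomological dimension is due to Dydak--Walsh \cite{DW}, following Dranishnikov \cite{Dranishnikov}.

Our examples have neither stable rank one nor real rank zero, and we do not realize them as crossed products. In particular, we do not settle the Phillips--Toms conjecture for general amenable groups; see \cite{EN} for recent progress on it.

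Section \ref{sec:stable} contains the definitions. In section \ref{sec:obstructed} we introduce an obstruction to sections of fibre bundles and prove its permanence properties. The space $X$ is constructed in section \ref{sec:space}. In section \ref{sec:algebra} we build $\A$ and prove its regularity properties, and in section \ref{sec:failure} we finish the proof of Theorem \ref{thm:main}.

\section{Stable comparison}\label{sec:stable}

We write $\precsim$ for Cuntz subequivalence, $T(\A)$ for the tracial states of $\A$, and $d_\tau$ for the dimension function of $\tau\in T(\A)$. The unit of $M_k(\A)$ is denoted by $1_k$. We will use the fact that $\|a-b\|<\eps$ implies $(a-\eps)_+\precsim b$ for positive $a$ and $b$.

\begin{Def}
Let $\A$ be a simple, unital, nuclear, infinite dimensional $C^*$-algebra with $T(\A)\neq\emptyset$.
\begin{enumerate}
\item $\A$ has \emph{stable comparison} if, whenever $a,b\in M_\infty(\A)_+$ satisfy $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(\A)$, and $\eps>0$, there is $k$ with
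$$(a-\eps)_+\oplus1_k\precsim b\oplus1_k.$$
\item $\A$ is \emph{stably tracially $\Zh$-absorbing} if, given a finite set $F\subseteq\A$, $\eps>0$, $m\geq1$ and a non-zero $a\in\A_+$, there are $k$ and a c.p.c.\ order zero map $\theta:M_m\to\A$ such that
$$(1-\theta(1))\oplus1_k\precsim a\oplus1_k$$
and $\|[\theta(x),y]\|<\eps$ for all contractions $x\in M_m$ and all $y\in F$.
\end{enumerate}
\end{Def}

Requiring $k=0$ gives strict comparison and the tracial $\Zh$-absorption of \cite{HO}, respectively. Any other projection could be allowed in place of $1_k$, since it has a complement in some matrix algebra over $\A$.

\begin{Rmk}
If $\A$ has stable rank one then projections cancel from Cuntz inequalities (\cite{RW}), so stable comparison and strict comparison agree. This applies to simple unital AH algebras with diagonal connecting maps (\cite{EHT}). Some twisting of the connecting maps is therefore needed in Theorem \ref{thm:main}.
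\end{Rmk}

\begin{Notation}\label{not:bundles}
Vector bundles are complex and carry Hermitian metrics, and $\C^k$ also denotes a trivial bundle. For a bundle $E$ over a compact space, $\End(E)$ is the $C^*$-algebra of its endomorphisms.

For finite dimensional Hilbert spaces $V$ and $V'$, let $\Emb(V,V')$ be the space of linear isometries $V\to V'$. Let $\Rep(V)$ be the space of pairs of c.p.\ order zero maps $\mu:M_2\to\End(V)$ and $\nu:M_3\to\End(V)$ with commuting ranges and $\mu(1)+\nu(1)=1$. A c.p.\ map $\mu$ has order zero exactly when $\mu(x)\mu(y)=\mu(1)\mu(xy)$ for all $x,y$ (\cite{WZ}). Hence both spaces are compact semialgebraic sets. Note that $\Rep(\C)=\emptyset$, since order zero maps from $M_2$ or $M_3$ to $\C$ vanish.

Applying these constructions fibrewise to vector bundles gives fibre bundles $\Emb(E,Q)$ and $\Rep(E)$. The first has a section exactly when $E$ embeds into $Q$. Let
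$$\Zh_{2,3}=\{f\in C([0,1],M_2\otimes M_3): f(0)\in M_2\otimes1,\ f(1)\in1\otimes M_3\}.$$
A unital homomorphism $\Zh_{2,3}\to\End(E)$ gives a section of $\Rep(E)$, by composing it with $x\mapsto(1-t)x\otimes1$ and $y\mapsto t\,1\otimes y$.
\end{Notation}

\section{Obstructed bundles}\label{sec:obstructed}

In this section all spaces have the homotopy type of CW complexes, and $G=\Z/3$. We write $\widehat S$ for the Bousfield--Kan $3$-completion of $S$, with $\widehat\emptyset=\emptyset$. We need the following facts from \cite{BK}.
\begin{itemize}
\item Completion is a functor, with a natural map $S\to\widehat S$, and it can be applied fibrewise.
\item $\Map(-,\widehat S)$ takes mod $3$ homology equivalences to weak equivalences.
\item If $S$ is a finite complex, then $\widehat S$ is naturally the homotopy limit of a tower $(S_m)$ in which each $S_m$ has finitely many components and finite homotopy groups, vanishing above degree $m$. One takes for $S_m$ the $m$-th Postnikov section of the $m$-th stage of the Bousfield--Kan tower.
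\end{itemize}

We also use two deeper theorems. The first is the generalized Sullivan conjecture, proved by Miller, Carlsson and Lannes. For a $G$-space $T$, let $T^{hG}=\Map_G(EG,T)$.

\begin{Thm}[\cite{Carlsson,DMN,Lannes}]\label{thm:sullivan}
If $S$ is a finite $G$-CW complex, then the natural map $\widehat{S^G}\to(\widehat S)^{hG}$ is a weak equivalence.
\end{Thm}

A space $T$ is \emph{$BG$-null} if $T\to\Map(BG,T)$ is a weak equivalence. Every space $F$ has a $BG$-nullification $F\to PF$. It induces a weak equivalence $\Map(PF,T)\to\Map(F,T)$ for every $BG$-null $T$.

\begin{Thm}[\cite{McGibbon}]\label{thm:mcgibbon}
If $F$ is a connected infinite loop space whose fundamental group is a torsion group, then the $3$-completion of $PF$ is contractible.
\end{Thm}

\begin{Lemma}\label{lemma:constant}
Let $S$ be a finite complex and let $F$ be a simply connected infinite loop space. Then the inclusion of constant maps $\widehat S\to\Map(F,\widehat S)$ is a weak equivalence.
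\end{Lemma}
\begin{proof}
Theorem \ref{thm:sullivan}, applied to the trivial action, shows that $\widehat S$ is $BG$-null. Nullification preserves simple connectivity, so $PF$ has the same mod $3$ homology as its completion. By Theorem \ref{thm:mcgibbon}, this is the homology of a point. Hence $\widehat S\simeq\Map(PF,\widehat S)\simeq\Map(F,\widehat S)$.
\end{proof}

For the rest of the section, $\Sc\to Y$ is a locally trivial bundle whose fibre is a finite complex, possibly empty. We regard it as a homotopy coherent diagram $y\mapsto\Sc_y$ over $Y$, whose homotopy limit is the space of sections. Put
$$\widehat\Gamma(Y,\Sc)=\holim_{y\in Y}\widehat{\Sc_y}.$$
This is the space of sections of the fibrewise completion. Pullbacks of $\Sc$ are again denoted by $\Sc$.

\begin{Def}
We say that $\Sc$ is \emph{obstructed} over $Y$ if $\widehat\Gamma(Y,\Sc)=\emptyset$. A map $Y'\to Y$ is \emph{faithful} if every bundle which is obstructed over $Y$ is obstructed over $Y'$.
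\end{Def}

An obstructed bundle has no section. A bundle with empty fibre over a non-empty base is obstructed, and so is any bundle which has an obstructed pullback. Homotopy equivalences are faithful, as are compositions of faithful maps.

The next lemma is a form of Zabrodsky's lemma.

\begin{Lemma}\label{lemma:fibration}
A fibration $Y'\to Y$ whose fibres have the homotopy type of a simply connected infinite loop space is faithful.
\end{Lemma}
\begin{proof}
Let $F_y$ be the fibre over $y$. The pullback of $\Sc$ is constant on $F_y$, so by Lemma \ref{lemma:constant},
\[
\widehat\Gamma(Y',\Sc)\simeq\holim_{y\in Y}\Map(F_y,\widehat{\Sc_y})\simeq\holim_{y\in Y}\widehat{\Sc_y}=\widehat\Gamma(Y,\Sc).\qedhere
\]
\end{proof}

\begin{Lemma}\label{lemma:skeleton}
Let $Y$ be a CW complex with finite skeleta $Y^{(m)}$. If $\Sc$ is obstructed over $Y$, then it is obstructed over $Y^{(m)}$ for all large $m$.
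\end{Lemma}
\begin{proof}
Suppose not. Then $\Sc$ is not obstructed over any skeleton, so the spaces
$$\Gamma_m=\holim_{y\in Y^{(m)}}(\Sc_y)_m$$
are non-empty. They form a tower with homotopy limit $\widehat\Gamma(Y,\Sc)$. Each $\Gamma_m$ is the space of sections of a fibration over a finite complex, whose fibre has finitely many components and finite homotopy groups. By induction over the cells, $\pi_0(\Gamma_m)$ is finite. Therefore $\varprojlim\pi_0(\Gamma_m)$ is non-empty. The map from $\pi_0$ of the homotopy limit of a tower to this inverse limit is onto. Hence $\widehat\Gamma(Y,\Sc)\neq\emptyset$, a contradiction.
\end{proof}

Let $W$ be the universal rank two bundle over $\HP=BSU(2)$. The point of the following lemma is that $a$ and $b$ are arbitrary.

\begin{Lemma}\label{lemma:twist}
Let $E$ and $Q$ be vector bundles over $Y$, and let $a,b\geq0$. Over $Y\times\HP$, put
$$E'=(E\otimes W)\oplus\C^a,\qquad Q'=(Q\otimes W)\oplus\C^b.$$
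\begin{enumerate}
\item If $\Emb(E,Q)$ is obstructed, then so is $\Emb(E',Q')$.
\item If $\Rep(E)$ is obstructed, then so is $\Rep(E')$.
\end{enumerate}
\end{Lemma}
\begin{proof}
In either case, let $\Sc$ be the given bundle and $\Sc'$ the new one. Embed $G$ into $SU(2)$ by $\lambda\oplus\bar\lambda$, where $\lambda$ is a non-trivial character. It suffices to show that $\Sc'$ is obstructed over $Y\times BG$.

Over $\{y\}\times BG$, the bundles $E'$ and $Q'$ are associated to the representations
$$V_y=(E_y\otimes\lambda)\oplus(E_y\otimes\bar\lambda)\oplus\C^a,\qquad
V'_y=(Q_y\otimes\lambda)\oplus(Q_y\otimes\bar\lambda)\oplus\C^b.$$
Thus $\Sc'$ is associated to the $G$-space $T_y=\Emb(V_y,V'_y)$ in the first case, and to $T_y=\Rep(V_y)$ in the second. In both cases $G$ acts by conjugation. This is a linear action on a compact semialgebraic set, so $T_y$ admits an equivariant triangulation.

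The characters $\lambda$, $\bar\lambda$ and $1$ are distinct. A fixed point of $T_y$ consists of intertwiners, so it can be restricted to the $\lambda$-isotypic subspaces. This gives a map $T_y^G\to\Sc_y$. We now have maps
$$(\widehat{T_y})^{hG}\longleftarrow\widehat{T_y^G}\longrightarrow\widehat{\Sc_y}.$$
They are equivariant for the unitary groups of $E_y$ and $Q_y$, and hence are maps of diagrams over $Y$. The left one is a weak equivalence by Theorem \ref{thm:sullivan}. We obtain
$$\widehat\Gamma(Y\times BG,\Sc')\simeq\holim_{y\in Y}(\widehat{T_y})^{hG}\simeq\holim_{y\in Y}\widehat{T_y^G}\longrightarrow\widehat\Gamma(Y,\Sc).$$
The last space is empty, so the first is empty as well.
\end{proof}

\section{An acyclic compactum}\label{sec:space}

Generalized cohomology theories are extended from finite complexes to compact metrizable spaces by continuity. We call a space \emph{acyclic} if all of its reduced generalized cohomology groups vanish. Recall that $\dim_\Z X\leq3$ means that every map from a closed subset of $X$ to $K(\Z,3)$ extends over $X$.

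\begin{Notation}
Suppose that rank two bundles $W_0,W_1,\ldots$ over some space are given. For a sequence $c=(c_0,c_1,\ldots)$ of non-negative integers, put
$$F_0(c)=\C^{c_0},\qquad F_{n+1}(c)=(F_n(c)\otimes W_n)\oplus\C^{c_{n+1}}.$$
The bundle $F_n(c)$ involves only $W_0,\ldots,W_{n-1}$. Its rank $r_n(c)=\sum_{i\leq n}2^{n-i}c_i$ depends only on $c$.
\end{Notation}

The aim of this section is to prove the following.

\begin{Thm}\label{thm:space}
Let $c^0$ be a sequence with $c^0_0=1$. For each $j\geq1$, let $c^j$ and $d^j$ be sequences with $r_j(c^j)>r_j(d^j)$. Then there are a compact, connected, metrizable space $X$ and rank two bundles $W_0,W_1,\ldots$ over $X$ such that:
\begin{enumerate}
\item $X$ is acyclic and $\dim_\Z X\leq3$.
\item $F_n(c^j)$ does not embed into $F_n(d^j)$ whenever $n\geq j\geq1$.
\item There is no unital homomorphism $\Zh_{2,3}\to\End(F_n(c^0))$ for any $n$.
\end{enumerate}
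\end{Thm}

\begin{Lemma}\label{lemma:resolution}
Let $K$ be a $3$-connected finite polyhedron, let $C\subseteq K$ be closed and let $u:C\to K(\Z,3)$ be a map. There are a $3$-connected space $Y$ with finitely generated homotopy groups and a faithful map $\pi:Y\to K$ such that $\pi$ is stably null-homotopic and $u\circ\pi$ extends from $\pi^{-1}(C)$ over $Y$.
\end{Lemma}
\begin{proof}
Extend $u$ to a neighbourhood of $C$. Subdivide $K$ so that the union $L$ of the closed simplices meeting $C$ lies in this neighbourhood. Let $D$ be the union of the closed simplices missing $C$. Let $Y_1$ be the double mapping cylinder of
$$L\longleftarrow L\cap D\xrightarrow{\ (\mathrm{id},u)\ }D\times K(\Z,3).$$
It projects onto $K=L\cup D$, and the preimage of $C$ is the copy of $C$ in $L$. The map $u$ extends over $Y_1$: use $u$ on $L$ and on the cylinder, and the second coordinate on $D\times K(\Z,3)$.

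For a bundle $\Sc$ over $K$, the space $\widehat\Gamma(Y_1,\Sc)$ is the homotopy pullback of
$$\widehat\Gamma(L,\Sc)\longrightarrow\widehat\Gamma(L\cap D,\Sc)\longleftarrow\widehat\Gamma(D\times K(\Z,3),\Sc).$$
By the proof of Lemma \ref{lemma:fibration}, the map from $\widehat\Gamma(D,\Sc)$ to the right hand term is a weak equivalence. Hence $\widehat\Gamma(Y_1,\Sc)\simeq\widehat\Gamma(K,\Sc)$, and $Y_1\to K$ is faithful. This map is a homotopy pushout of $3$-connected maps, so $Y_1$ is $2$-connected. The homology groups of $Y_1$ are finitely generated, and hence so are its homotopy groups.

Let $Y_2$ be the homotopy fibre of the composition $Y_1\to K\to\Omega^\infty\Sigma^\infty K$. By construction, $Y_2\to K$ is stably null-homotopic. The fibre of $Y_2\to Y_1$ is $\Omega^{\infty+1}\Sigma^\infty K$, which is a $2$-connected infinite loop space with finitely generated homotopy groups. So $Y_2$ is $2$-connected with finitely generated homotopy groups, and $Y_2\to Y_1$ is faithful by Lemma \ref{lemma:fibration}.

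Finally, let $Y\to Y_2$ be the $3$-connected cover. Its fibre is $K(\pi_3(Y_2),2)$, so it is faithful by the same lemma. The composition $Y\to K$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}]
We construct $3$-connected finite polyhedra $K_N$, stably null-homotopic maps $K_{N+1}\to K_N$, and rank two bundles $W_N$ over $K_{N+1}$. We require that the following finitely many bundles be obstructed over $K_N$:
\begin{equation}\label{eq:list}
\Rep(F_n(c^0))\quad(0\leq n\leq N),\qquad \Emb(F_n(c^j),F_n(d^j))\quad(1\leq j\leq n\leq N).
\end{equation}
Let $K_0$ be a point. The requirement holds there because $\Rep(\C)=\emptyset$.

Once $K_n$ is constructed, there are countably many pairs consisting of a subcomplex of an iterated barycentric subdivision of $K_n$ and a homotopy class of maps from it to $K(\Z,3)$. List them as $(L_{n,i},u_{n,i})$, $i\geq0$, with repetitions allowed. Fix in advance an enumeration $N\mapsto(n(N),i(N))$ of all pairs of non-negative integers such that $n(N)\leq N$.

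Suppose that $K_N$ is constructed. Apply Lemma \ref{lemma:resolution} to $K_N$, the preimage of $L_{n(N),i(N)}$, and the pullback of $u_{n(N),i(N)}$. This gives a faithful map $Y\to K_N$. Over $Y\times\HP$, put $W_N=W$. We claim that the bundles in \eqref{eq:list}, with $N+1$ in place of $N$, are obstructed over $Y\times\HP$. Those with $n\leq N$ are already obstructed over $Y\times\{\mathrm{pt}\}$. The one with $j=n=N+1$ has empty fibre, since $r_j(c^j)>r_j(d^j)$. The remaining ones are obstructed by Lemma \ref{lemma:twist}.

The space $Y\times\HP$ is $3$-connected and has finitely generated homotopy groups. It is therefore homotopy equivalent to a CW complex with finite skeleta. By Lemma \ref{lemma:skeleton}, our finitely many bundles are all obstructed over one skeleton of dimension at least $4$. This skeleton is $3$-connected. Let $K_{N+1}$ be a finite polyhedron homotopy equivalent to it. We use the map $K_{N+1}\to Y\times\HP$ to pull back $W_N$, and we compose it with the map to $K_N$. This completes the induction.

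Let $X=\varprojlim K_N$, and pull the bundles $W_N$ back to $X$. The bonding maps are stably null-homotopic, so $X$ is acyclic.

Let $C\subseteq X$ be closed and let $u:C\to K(\Z,3)$ be a map. By continuity of \v Cech cohomology, there are $n$ and $i$ such that $C$ projects into $L_{n,i}$ and $u$ is homotopic to the pullback of $u_{n,i}$. Choose $N$ with $(n(N),i(N))=(n,i)$. The pullback of $u_{n,i}$ extends over $K_{N+1}$, and hence over $X$. By the homotopy extension theorem, $u$ extends too. This proves (1).

We have $C(X)=\varinjlim C(K_N)$. Subequivalence of projections in an inductive limit holds at a finite stage. So an embedding of $F_n(c^j)$ into $F_n(d^j)$ over $X$ would give one over some $K_N$ with $N\geq n$, contrary to \eqref{eq:list}. This proves (2).

The algebra $\Zh_{2,3}$ is semiprojective (\cite{ELP}). A unital homomorphism from it to $\End(F_n(c^0))$ over $X$ would therefore give one over some $K_N$ with $N\geq n$. This again contradicts \eqref{eq:list}, and proves (3).
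\end{proof}

\section{Twisted Goodearl algebras}\label{sec:algebra}

Fix a simple, unital, infinite dimensional AF algebra $\B$. After telescoping a Bratteli diagram, we can write $\B=\varinjlim(\B_n,\beta_n)$, where $\B_0=\C$, each $\B_n$ is finite dimensional, and $\beta_n$ is unital with all multiplicities at least $2^{n+3}$. Single out one summand at each stage, so that $\B_n=M_{k_n}\oplus\B_n'$. Put $l_n=k_{n+1}-2k_n$. Up to unitary equivalence,
$$\beta_n(b)=\bigl(\diag(b_1,b_1,\gamma_n(b)),\ \beta_n'(b)\bigr),\qquad b=(b_1,b')\in\B_n,$$
for unital homomorphisms $\gamma_n:\B_n\to M_{l_n}$ and $\beta'_n:\B_n\to\B_{n+1}'$. All multiplicities of
$$\psi_n=(\gamma_n,\beta_n'):\B_n\to M_{l_n}\oplus\B'_{n+1}$$
are at least $2^{n+2}$.

We now choose the sequences for Theorem \ref{thm:space}. Let $c^0=(1,l_0,l_1,\ldots)$, so that $r_n(c^0)=k_n$. For $j\geq1$, let $\bar e_j=(\diag(1_{2k_j},0),0)\in\B_{j+1}$, and consider the projections
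$$\bar p_j=\bar e_j\oplus1_j,\qquad \bar q_j=(1-\bar e_j)^{\oplus j}\oplus1_j$$
in matrices over $\B_{j+1}$. Put
$$c^j_n=(j+1)c^0_n,\quad d^j_n=jc^0_n\quad(n\leq j),\qquad c^j_{j+1}=jl_j,\quad d^j_{j+1}=2jl_j.$$
For $n\geq j+1$, let $c^j_{n+1}$ and $d^j_{n+1}$ be the ranks of $\gamma_n(\bar p_j)$ and $\gamma_n(\bar q_j)$, where the projections are first mapped into matrices over $\B_n$. We have $r_j(c^j)=(j+1)k_j>jk_j=r_j(d^j)$.

Let $X$ and $W_n$ be given by Theorem \ref{thm:space}. Put $E_n=F_n(c^0)$, so that
$$E_{n+1}=(E_n\otimes W_n)\oplus\C^{l_n},$$
and set $\A_n=\End(E_n)\oplus\B_n'$. Choose a sequence $(x_n)$ in $X$ each of whose tails is dense. Choose an orthonormal basis of the fibre of $E_n$ at $x_n$. Evaluation at $x_n$ then gives a surjection $\ev_n:\A_n\to\B_n$. Define $\varphi_n:\A_n\to\A_{n+1}$ by
$$\varphi_n(a)=\bigl((a_1\otimes1_{W_n})\oplus\gamma_n(\ev_n(a)),\ \beta_n'(\ev_n(a))\bigr),\qquad a=(a_1,a').$$
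These maps are unital and injective. Let
$$\A=\varinjlim(\A_n,\varphi_n),$$
and regard each $\A_n$ as a subalgebra of $\A$.

\begin{Notation}
Let $e_n\in\A_{n+1}$ be the projection onto $E_n\otimes W_n$ in the first summand, and let $f_n=1-e_n$. Both commute with $\A_n$. We view $M_{l_n}\oplus\B_{n+1}'$ as a unital subalgebra of $f_n\A_{n+1}f_n$, using constant functions. Then
\begin{equation}\label{eq:corner}
f_na=\psi_n(\ev_n(a))\quad(a\in\A_n),\qquad \tau(e_n)\leq\frac{2k_n}{k_{n+1}}\leq2^{-n-2}\quad(\tau\in T(\A)).
\end{equation}
\end{Notation}

\begin{Lemma}\label{lemma:invariant}
$\A$ is simple, and its Elliott invariant is isomorphic to that of $\B$.
\end{Lemma}
\begin{proof}
A non-zero ideal of $\A$ contains a non-zero element $a=(a_1,a')$ of some $\A_n$. If $a'\neq0$, then $\ev_n(a)\neq0$. Otherwise $a_1(x_m)\neq0$ for some $m\geq n$. The image of $a$ in $\A_m$ has $a_1\otimes1$ as a direct summand, so $\ev_m(a)\neq0$. In either case $\ev_m(a)\neq0$ for some $m\geq n$. All multiplicities of $\psi_m$ are positive, so $a$ is non-zero in every irreducible representation of $\A_{m+1}$. Hence $a$ is full, and $\A$ is simple.

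Since $X$ is connected and acyclic, $K^0(X)=\Z$ and $K^1(X)=0$. Thus $K_1(\A_n)=0$, and taking ranks identifies $K_0(\A_n)$ with $K_0(\B_n)$ as ordered groups with order unit. The maps $\varphi_n$ and $\beta_n$ have the same effect on ranks. So $K_1(\A)=0$ and $K_0(\A)\cong K_0(\B)$ as ordered groups with order unit.

The traces of $\B$ correspond bijectively to the states on $K_0(\B)$. It remains to prove the same for $\A$. Given a state on $K_0(\A)$, the tracial states of $\A_n$ which induce its restriction form a non-empty compact set. These sets form an inverse system, so the state is induced by a trace of $\A$.

Suppose that $\tau,\tau'\in T(\A)$ induce the same state. They agree on projections, and hence on finite dimensional subalgebras. By \eqref{eq:corner}, for $a\in\A_n$ and $m\geq n$,
$$|\tau(a)-\tau'(a)|=|\tau(e_ma)-\tau'(e_ma)|\leq2^{-m-1}\|a\|.$$
Therefore $\tau=\tau'$.
\end{proof}

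\begin{Lemma}\label{lemma:projections}
Let $a\in M_m(\A)_+$ and $\eps,\delta>0$. There are projections $p,q\in M_m(\A)$ such that
$$q\precsim a,\qquad(a-\eps)_+\precsim q\oplus p,\qquad\tau(p)<\delta\quad(\tau\in T(\A)).$$
\end{Lemma}
\begin{proof}
Choose $n$ with $m2^{-n-2}<\delta$ and $a'\in M_m(\A_n)_+$ with $\|a-a'\|<\eps/2$. Put $h=(a'-\eps/2)_+$. Then $(a-\eps)_+\precsim h\precsim a$. The projection $p=e_n^{\oplus m}$ commutes with $h$. By \eqref{eq:corner}, $(1-p)h$ has finite spectrum. Let $q$ be its support projection. Then $q\precsim h\precsim q\oplus p$.
\end{proof}

\begin{Prop}\label{prop:stable}
$\A$ has stable comparison and is stably tracially $\Zh$-absorbing.
\end{Prop}
\begin{proof}
Suppose that $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(\A)$, and let $\eps>0$. Put $g(t)=\min(1,2t/\eps)$, so that
$$d_\tau((a-\eps/2)_+)\leq\tau(g(a))\leq d_\tau(a).$$
The functions $\tau\mapsto d_\tau((b-\eta)_+)-\eta-\tau(g(a))$ are lower semicontinuous. As $\eta$ decreases to $0$, they increase to a strictly positive function. Since $T(\A)$ is compact, there is $\eta>0$ with
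$$d_\tau((a-\eps/2)_+)+\eta<d_\tau((b-\eta)_+)\qquad(\tau\in T(\A)).$$
Apply Lemma \ref{lemma:projections} to $(a-\eps/2)_+$ and to $b$, with $\delta=\eta/2$. We obtain projections $p,q,p',q'$ such that
$$q\precsim(a-\eps/2)_+,\qquad(a-\eps)_+\precsim q\oplus p,\qquad q'\precsim b,\qquad(b-\eta)_+\precsim q'\oplus p',$$
and $\tau(p),\tau(p')<\eta/2$ for all $\tau$. It follows that $\tau(q\oplus p)<\tau(q')$ for all $\tau$.

By Lemma \ref{lemma:invariant}, $K_0(\A)$ is a simple dimension group whose states come from traces. An element of such a group which is strictly positive on all states is positive. Hence there is $k$ with $q\oplus p\oplus1_k\precsim q'\oplus1_k$. This gives $(a-\eps)_+\oplus1_k\precsim b\oplus1_k$, which proves stable comparison.

Now let a finite set $F\subseteq\A$, an integer $m\geq1$ and a non-zero $a\in\A_+$ be given. By simplicity, $\inf_\tau d_\tau(a)>0$. After a small perturbation we may assume that $F\subseteq\A_n$, where
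$$(m+1)2^{-n-2}<\inf_\tau d_\tau(a).$$
The relative commutant of $\psi_n(\B_n)$ in $M_{l_n}\oplus\B_{n+1}'$ is a direct sum of matrix algebras of size at least $2^{n+2}$. Map $M_m$ into each of them with the largest possible multiplicity. This defines a homomorphism $\theta:M_m\to f_n\A f_n$ with $\tau(f_n-\theta(1))\leq m2^{-n-2}$ for all $\tau$. By \eqref{eq:corner}, the range of $\theta$ commutes with $\A_n$, and $\tau(1-\theta(1))<d_\tau(a)$ for all $\tau$. Since $1-\theta(1)$ is a projection, stable comparison gives $(1-\theta(1))\oplus1_k\precsim a\oplus1_k$ for some $k$.
\end{proof}

\section{Failure of $\Zh$-absorption}\label{sec:failure}

We keep the notation of the previous section. The next lemma shows that the number of units added in Proposition \ref{prop:stable} cannot be bounded.

\begin{Lemma}\label{lemma:nocomparison}
For every $j\geq1$, the projection $p_j=e_j\oplus1_j$ is not subequivalent to $q_j=f_j^{\oplus j}\oplus1_j$ in matrices over $\A$.
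\end{Lemma}
\begin{proof}
For $n\geq j+1$, the first components of $p_j$ and $q_j$ in matrices over $\A_n$ have vector bundles over $X$ as their ranges. We claim that these are isomorphic to $F_n(c^j)$ and $F_n(d^j)$. For $n=j+1$ they are
$$(E_j^{\oplus(j+1)}\otimes W_j)\oplus\C^{jl_j}\qquad\text{and}\qquad(E_j^{\oplus j}\otimes W_j)\oplus\C^{2jl_j},$$
as required. At each later stage, $p_j$ and $q_j$ have the same ranks in the summands of $\A_n$ as $\bar p_j$ and $\bar q_j$ have in those of $\B_n$. Thus $\varphi_n$ tensors the two bundles with $W_n$ and adds trivial bundles of ranks $c^j_{n+1}$ and $d^j_{n+1}$. The claim follows by induction.

A subequivalence $p_j\precsim q_j$ over $\A$ would hold over some $\A_n$. It would give an embedding of $F_n(c^j)$ into $F_n(d^j)$, contrary to Theorem \ref{thm:space}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Simplicity and (1) are Lemma \ref{lemma:invariant}, and (2) is Proposition \ref{prop:stable}. Part (3) follows from the construction and Theorem \ref{thm:space}(1). It remains to prove (4).

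By Lemma \ref{lemma:nocomparison}, $e_j\not\precsim f_j^{\oplus j}$. On the other hand, \eqref{eq:corner} gives
$$\tau(f_j^{\oplus j})-\tau(e_j)\geq\frac{3j-1}{4}\qquad(\tau\in T(\A)).$$
So the radius of comparison of $\A$ is infinite. In particular, $\A$ does not have strict comparison. By Proposition 2.2 and Theorem 3.3 of \cite{HO}, it is neither $\Zh$-absorbing nor tracially $\Zh$-absorbing.

Suppose that $\A$ has finite stable rank $s$. Then its Bass stable rank is at most $s$ (\cite{Rieffel}). Warfield's cancellation theorem \cite{Warfield} then says that if projections $p$ and $q$ satisfy $p\oplus1\sim q\oplus1$ and $1_s\precsim p$, then $p\sim q$. By stable comparison, there are a projection $r$ and $k\geq s$ with
$$e_s\oplus r\oplus1_k\sim f_s\oplus1_k.$$
Cancelling $k-s$ units, one at a time, gives $e_s\oplus1_s\precsim f_s\oplus1_s$. This contradicts Lemma \ref{lemma:nocomparison}.

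Finally, $\Zh$ contains a unital copy of $\Zh_{2,3}$ (\cite{JS}). The algebra $\Zh_{2,3}$ also has unital representations of dimensions $2$ and $3$, and hence of every dimension $m\geq2$. So a unital embedding of $\Zh$ or $M_m$ into $\A$ would give a unital homomorphism $\Zh_{2,3}\to\A$. By semiprojectivity there would be one into some $\A_n$, and hence into its summand $\End(E_n)$. This contradicts Theorem \ref{thm:space}(3).
\end{proof}

\begin{Rmk}
The last argument also rules out a unital copy of $M_2\oplus M_3$. A simple, unital, infinite dimensional algebra of real rank zero always contains one (\cite{PR}), so $\A$ does not have real rank zero. We do not know whether stable comparison implies $\Zh$-absorption for simple, separable, unital, nuclear algebras which have a trace and real rank zero.
\end{Rmk}

\begin{thebibliography}{99}
\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.
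\bibitem{Carlsson} G. Carlsson, \emph{Equivariant stable homotopy and Sullivan's conjecture}, Invent. Math. 103 (1991).
\bibitem{DHTW} M. Dadarlat, I. Hirshberg, A. S. Toms and W. Winter, \emph{The Jiang--Su algebra does not always embed}, Math. Res. Lett. 16 (2009).
\bibitem{Dranishnikov} A. N. Dranishnikov, \emph{On a problem of P. S. Aleksandrov}, Mat. Sb. 135 (1988).
\bibitem{DMN} W. Dwyer, H. Miller and J. Neisendorfer, \emph{Fibrewise completion and unstable Adams spectral sequences}, Israel J. Math. 66 (1989).
\bibitem{DZ} W. Dwyer and A. Zabrodsky, \emph{Maps between classifying spaces}, in Algebraic topology, Barcelona 1986, Lecture Notes in Math. 1298, Springer, 1987.
\bibitem{DW} J. Dydak and J. J. Walsh, \emph{Infinite-dimensional compacta having cohomological dimension two: an application of the Sullivan conjecture}, Topology 32 (1993).
\bibitem{ELP} S. Eilers, T. A. Loring and G. K. Pedersen, \emph{Stability of anticommutation relations: an application of noncommutative CW complexes}, J. Reine Angew. Math. 499 (1998).
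\bibitem{EHT} G. A. Elliott, T. M. Ho and A. S. Toms, \emph{A class of simple $C^*$-algebras with stable rank one}, J. Funct. Anal. 256 (2009).
\bibitem{EN} G. A. Elliott and Z. Niu, \emph{Mean dimension and radius of comparison}, arXiv:2610.11143.
\bibitem{EHSSTW} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White, \emph{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.
\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010).
\bibitem{Goodearl} K. R. Goodearl, \emph{Notes on a class of simple $C^*$-algebras with real rank zero}, Publ. Mat. 36 (1992).
\bibitem{HO} I. Hirshberg and J. Orovitz, \emph{Tracially $\Zh$-absorbing $C^*$-algebras}, J. Funct. Anal. 265 (2013).
\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless $C^*$-algebra}, Amer. J. Math. 121 (1999).
\bibitem{Lannes} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES 75 (1992).
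\bibitem{McGibbon} C. A. McGibbon, \emph{Infinite loop spaces and Neisendorfer localization}, Proc. Amer. Math. Soc. 125 (1997).
\bibitem{Neisendorfer} J. A. Neisendorfer, \emph{Localization and connected covers of finite complexes}, Contemp. Math. 181 (1995).
\bibitem{OAI} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, 2026, github.com/openai/math.
\bibitem{PR} F. Perera and M. R{\o}rdam, \emph{AF-embeddings into $C^*$-algebras of real rank zero}, J. Funct. Anal. 217 (2004).
\bibitem{Rieffel} M. A. Rieffel, \emph{Dimension and stable rank in the $K$-theory of $C^*$-algebras}, Proc. London Math. Soc. 46 (1983).
\bibitem{RW} M. R{\o}rdam and W. Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. 642 (2010).
\bibitem{Toms} A. S. Toms, \emph{On the classification problem for nuclear $C^*$-algebras}, Ann. of Math. 167 (2008).
\bibitem{V1} J. Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. 154 (1998).
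\bibitem{V2} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. 12 (1999).
\bibitem{Warfield} R. B. Warfield, Jr., \emph{Cancellation of modules and groups and stable range of endomorphism rings}, Pacific J. Math. 91 (1980).
\bibitem{Winter} W. Winter, \emph{Nuclear dimension and $\Zh$-stability of pure $C^*$-algebras}, Invent. Math. 187 (2012).
\bibitem{WZ} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. 2 (2009).
\end{thebibliography}

\end{document}
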